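\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\cS}{\mathcal S}
\newcommand{\Ad}{\operatorname{Ad}}
\begin{document}
\pagestyle{plain}
\title{Iterated logarithms in the asymptotics\\ of moment map flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a reductive group acting on a K\"ahler manifold, we describe the gradient flow of the Kempf-Ness function in terms of $t,\log t,\log\log t,\dots$, with a convergent remainder. This proves a conjecture of Ib\'a\~nez N\'u\~nez in a sharper form. Applications are given to the Ricci flow on nilpotent Lie groups and to the Calabi flow.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the long-time behavior of gradient flows of Kempf-Ness functions. For quiver representations, Haiden, Katzarkov, Kontsevich and Pandit \cite{HKKP} discovered that these flows are governed by iterated logarithms. Ib\'a\~nez N\'u\~nez \cite{IN} extended the underlying filtration to arbitrary GIT quotients, where it is called the {\it iterated balanced filtration}, and conjectured that it describes the flow up to a bounded error. We prove this conjecture, and show moreover that the renormalized flow converges.

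\medskip
Let $G$ be a connected complex reductive group with maximal compact subgroup $K=\{g\,;\,g^*g=1\}$. Fix a $K$-invariant inner product on $\fp:=\sqrt{-1}\operatorname{Lie}K$. Let $G$ act holomorphically on a K\"ahler manifold $M$, with $K$ acting by isometries, and write $\xi_M$ for the real vector field generated by $\xi$. A {\it moment map} is a $K$-equivariant map $\mu:M\to\fp$ such that
$$
\operatorname{grad}\langle\mu,\xi\rangle=2\,\xi_M,\qquad \xi\in\fp.
\leqno{(1.1)}
$$
A unitary representation $V$ has the moment map $\mu_V$ given by $\langle\mu_V(v),\xi\rangle=(\xi v,v)$. For $x\in M$, we call $\cS=(G,M,\mu,x)$ a {\it system}, and we call $x$ {\it semistable} if $\overline{Gx}$ meets $\mu^{-1}(0)$. A {\it solution} of $\cS$ is a path $g:[t_0,\infty)\to G$ with
$$
\dot g\,g^{-1}=-\mu(gx).
\leqno{(1.2)}
$$
Its image in $K\backslash G$ is a downward gradient line of the Kempf-Ness function of $x$. Put $h(t):=g(t)^*g(t)$, $\log_0t:=t$ and $\log_{j+1}t:=\log(\log_jt)$. Our main result is the following:

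\medskip\noindent
{\bf Theorem A:}
{\em Assume that $x$ is semistable or that $M$ is compact. Then there are $b\in G$ and commuting elements $\lambda_0,\dots,\lambda_r\in\fp$, with $r\le\operatorname{rank}G$, such that for
$$
\Lambda(t):=\lambda_0\,t+\lambda_1\log t+\dots+\lambda_r\log_rt
$$
and for every solution of $(1.2)$, the limit
$$
\lim_{t\to\infty}\;e^{\Lambda(t)/2}\,(b^{-1})^*\,h(t)\,b^{-1}\,e^{\Lambda(t)/2}
\leqno{(1.3)}
$$
exists in $\exp\fp$ and commutes with all $\lambda_j$. The data $b,\lambda_j$ are constructed in Section $2$, and $\lambda_0=0$ exactly when $x$ is semistable.}

\medskip
The next statement contains the conjecture of \cite{IN}, written in our normalization of signs and constants.

\medskip\noindent
{\bf Corollary B:}
{\em In Theorem A, there is $k\in K$ such that the elements $\nu_j:=\Ad(k^{-1})\lambda_j$ satisfy
$$
\log h(t)+\nu_0\,t+\nu_1\log t+\dots+\nu_r\log_rt=O(1).
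\leqno{(1.4)}
$$
If $x$ is a semistable point of a linearized algebraic action and the inner product is rational, then $(\nu_1,\dots,\nu_r)$ represents the iterated balanced filtration of $x$.}

\medskip
Left-invariant Ricci flows on nilpotent groups are known to converge after rescaling and change of basis (cf.~\cite{La}). Theorem A gives their behavior in a fixed basis.

\medskip\noindent
{\bf Corollary C:}
{\em Let $h_t$ be a left-invariant Ricci flow on a nilpotent Lie group. Then there are a basis $e_1,\dots,e_n$ of the Lie algebra and functions $\rho_i=t^{a_{i1}}(\log t)^{a_{i2}}\cdots(\log_{r-1}t)^{a_{ir}}$ such that
$$
h_t(e_i,e_j)=\{\delta_{ij}+o(1)\}\sqrt{\rho_i\rho_j}.
$$
The exponents are rational and depend only on the Lie algebra.}

\medskip
The method also applies in infinite dimensions. Let $\omega$ be a constant scalar curvature K\"ahler (cscK) metric on a compact manifold, and let $K$ be its connected group of Hamiltonian isometries. Small deformations $X_v$ are parametrized by points $v$ in a representation $V$ of $G=K^{\mathbb C}$. If $gv$ is small, then $X_{gv}\cong X_v$, and $\omega$ induces a K\"ahler metric $\omega_g$ on $X_v$ (see Section 5). Let $d_2$ denote the Mabuchi distance.

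\medskip\noindent
{\bf Theorem D:}
{\em Assume $0\in\overline{Gv}$, and let $b,\Lambda$ be the data of $(G,V,\mu_V,v)$. Then every weak Calabi flow $\omega(t)$ in the class $[\omega]$ on $X_v$ satisfies
$$
d_2\bigl(\omega(t),\,\omega_{\exp(-\Lambda(t)/2)\,b}\bigr)=O(1).
$$}

\medskip
The leading direction of the flow in Theorems A and D was found by Chen and Sun \cite{CS} (see also \cite{GRS}). Expansions up to $O(1)$ were obtained for quivers in \cite{HKKP}, and for the Yang-Mills flow on curves in \cite{HKKP2}. To our knowledge, they were not available for general reductive groups or for the Calabi flow.

Part of our argument parallels Mabuchi's construction of polybalanced metrics \cite{M}. He minimizes the Chow norm only in the directions complementary to a torus. The remaining moment map then lies in the Lie algebra of that torus, and its size is found by pairing with it. Similar steps recur here: see (3.6) for the partial minimization and (3.4) for the pairing. From \cite{HKKP} we take the use of approximate solutions with integrable error and the change of time $t\mapsto\log t$. The reduction to a slice follows \cite{CS} and \cite{Sz}.

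\section{Iterated relative semistability}

We describe three steps. Each moves $x$ within its orbit to a suitable position, and then produces a system $\cS'=(L,M',\mu',x')$ with $x'$ semistable. Here $L=L^*$ is a connected subgroup of $G$, with Lie algebra $\fl$ and the restricted inner product.

\medskip\noindent
{\em Step} (U): {\em $M$ is compact and $x$ is not semistable.} We use Kirwan's description of the unstable strata (\cite{Ki}, Sections 4 and 6; see also \cite{Ne}). After moving $x$ in its orbit, there is $0\ne\beta\in\fp$, with centralizer $L$, such that
$$
x':=\lim_{t\to\infty}e^{-t\beta}x\ \text{ exists, and }\ \overline{Lx'}\cap\mu^{-1}(\beta)\neq\emptyset.
\leqno{(2.1)}
$$
Let $M'$ be the component of the zero set of $\beta_M$ through $x'$. By equivariance $\mu(M')\subset\fl$. Put $\mu':=\mu-\beta$ and $\lambda_0:=2\beta$.

\medskip\noindent
{\em Step} (S): {\em $x$ is semistable.} Choose $x_0\in\overline{Gx}\cap\mu^{-1}(0)$, and let $V\subset T_{x_0}M$ be the orthogonal complement of the tangent space to $Gx_0$. By the holomorphic slice theorem \cite{Sj}, the stabilizer $H$ of $x_0$ is the complexification of $K\cap H$. Moreover, there are an $H$-invariant open neighborhood $U$ of $0$ in $V$ and an $H$-equivariant holomorphic map
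$$
\sigma:U\to M,\qquad \sigma(0)=x_0,\qquad d\sigma_0=\text{the inclusion of }V,
$$
inducing an open embedding $G\times_HU\to M$. After moving $x$ in its orbit, we thus have $x=\sigma(v)$ with $0\in\overline{Hv}$. Let $L$ be the identity component of $H$, and put $\cS':=(L,V,\mu_V,v)$. Note that $0\in\overline{Lv}$.

\medskip\noindent
{\em Step} (N): {\em $\cS=(G,V,\mu_V,v)$ with $v\neq0$ and $0\in\overline{Gv}$.} By the Kempf-Ness theorem, $[v]\in\mathbb P(V)$ is not semistable for the moment map $\mu_V(w)/|w|^2$. Apply (2.1) to $[v]$, and put $\lambda:=\beta/|\beta|^2$. Let $V_a$ be the $a$-eigenspace of $\lambda$. The eigenvalue of $\beta$ on the limit line in (2.1) is $|\beta|^2$, so that
$$
v=v_1+v_+,\qquad 0\ne v_1\in V_1,\quad v_+\in\bigoplus_{a>1}V_a.
\leqno{(2.2)}
$$
Let $L$ be the centralizer of $\lambda$. Since $\exp(\mathbb C\lambda)$ acts on $V_1$ by all nonzero scalars, we have $\mu_V(V_1)\subset\fl$, and by (2.1), $\overline{Lv_1}$ contains a point $y$ with $\mu_V(y)=\lambda/2$. Put $\cS':=(L,V_1,\mu_V-\lambda/2,v_1)$.

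The element $\lambda$ is Kempf's optimal one (\cite{Ke}, \cite{Ne}): it is shortest among those for which a point of $Gv$ has all its weights $\geq1$. It is rational if the inner product is rational on cocharacters.

\medskip
Starting from $\cS$, we apply (U) if $x$ is not semistable, and otherwise put $\lambda_0:=0$. We then apply (S) and (N) alternately, stopping when (S) produces $v=0$. Let $\lambda_1,\lambda_2,\dots$ be the elements produced by the steps (N).

All groups after the $j$-th step (N) centralize $\lambda_j$. From the following step (S) on, they also fix a point $y$ with $\mu_V(y)=\lambda_j/2$. Hence for $i>j$,
$$
[\lambda_i,\lambda_j]=0,\qquad\langle\lambda_i,\lambda_j\rangle=2(\lambda_iy,y)=0.
$$
Thus the process stops after $r\le\operatorname{rank}G$ steps (N). All $\lambda_j$ also commute with $\lambda_0$.

\medskip\noindent
{\bf Definition 2.3.} The point $x$ is {\it adapted} if no move within an orbit is needed at any step of this process.

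\medskip
In each step, replacing $x$ by $lx$ with $l\in L$ preserves the required position and replaces $x'$ by $lx'$. By induction, $bx$ is adapted for some $b\in G$. This defines the data in Theorem A.

For example, let $(\mathbb C^*)^2$ act on $\mathbb C^2$ with weights $(1,0)$ and $(1,1)$, and take the standard inner product. For $x=(1,1)$ we get $\lambda_1=(1,0)$ and $\lambda_2=(0,1)$. The squared moduli of the coordinates of $g(t)x$ decay like $1/t$ and $1/(t\log t)$.

\section{Comparison of flows for each fixed step}

Write $[g]$ for the class of $g$ in $K\backslash G$. This space is complete, simply connected and nonpositively curved, and $G$ acts isometrically on the right. If $g=ke^{\xi}\gamma$ with $k\in K$ and $\xi\in\fp$, then $\tau\mapsto[e^{\tau\xi}\gamma]$ is the geodesic from $[\gamma]$ to $[g]$, and $d([g],[\gamma])=|\xi|$. The {\it error} of a path $g(t)$ is
$$
E_g(t):=|(\dot gg^{-1})_{\fp}+\mu(gx)|,
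$$
where the subscript denotes the $\fp$-component.

For two paths $g=ke^\xi\gamma$, the first variation formula gives
$$
\tfrac12\tfrac{d}{dt}|\xi|^2=\langle(\dot gg^{-1})_{\fp},\Ad(k)\xi\rangle-\langle(\dot\gamma\gamma^{-1})_{\fp},\xi\rangle .
$$
We have $\langle\mu(gx),\Ad(k)\xi\rangle=\langle\mu(e^\xi\gamma x),\xi\rangle$. Hence by (1.1),
$$
\tfrac12\tfrac{d}{dt}|\xi|^2\le-2\int_0^1|\xi_M(e^{\tau\xi}\gamma x)|^2d\tau+|\xi|\,(E_g+E_\gamma).
\leqno{(3.1)}
$$
In particular, for $t\geq t_1$,
$$
d([g(t)],[\gamma(t)])\le d([g(t_1)],[\gamma(t_1)])+\int_{t_1}^t(E_g+E_\gamma).
\leqno{(3.2)}
$$

Along a solution, $|\mu(gx)|$ is non-increasing by (1.1). Therefore solutions exist for all later times, with any initial value. If $x$ is semistable, then
$$
\mu(g(t)x)\to0,\qquad\text{and hence}\qquad d([g(t)],[1])=o(t).
\leqno{(3.3)}
$$
To see this, let $F$ be the Kempf-Ness function. It is convex, and $\frac{d}{dt}F([g])=-|\mu|^2$ along a solution. Given $\epsilon>0$, choose $p\in G$ with $|\mu(px)|<\epsilon$. Convexity gives $F([g])\geq F([p])-\epsilon\,d([p],[g])$, so that $\int_{t_0}^t|\mu|^2\le C+\epsilon\int_{t_0}^t|\mu|$. Dividing by $t$, we get $\lim|\mu|\le\epsilon$.

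\medskip
Now consider one step from $\cS$ to $\cS'$, with $x$ in the required position. To a solution $\ell$ of $\cS'$, we shall associate a path
$$
\gamma_\ell(t):=a_\ell(t)\,e^{-\zeta(t)/2}\,\ell(s(t)),
$$
where $\zeta(t)\in\fp$ centralizes $L$. Fix one solution $\ell_0$ and put $\gamma_0:=\gamma_{\ell_0}$. For $R\geq0$, we estimate $\gamma_\ell$ at those large times $t$ for which
$$
d([\ell(s(t))],[\ell_0(s(t))])\le R.
\leqno{(*)}
$$
Constants may depend on $R$, but not on $\ell$ or $t$.

\medskip\noindent
{\em Step} (N): Put $s:=\log t$, $\zeta:=\lambda\log t$ and $a_\ell:=1$. By (3.3) for $\cS'$ and $(*)$, the operator norm of $\ell(s)$ on $V$ is $O(t^{\epsilon})$ for every $\epsilon>0$. Hence by (2.2), there is $c>0$ such that
$$
\gamma_\ell v=t^{-1/2}\{\ell v_1+O(t^{-c})\},\qquad
\dot\gamma_\ell\gamma_\ell^{-1}=-t^{-1}\mu_V(\ell v_1).
$$
By (3.3) again, $\mu_V(\ell_0v_1)\to\lambda/2$. Pairing with $\lambda$, we obtain
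$$
|\ell_0v_1|^2=\langle\mu_V(\ell_0v_1),\lambda\rangle\to|\lambda|^2/2.
\leqno{(3.4)}
$$
Thus $\ell v_1$ is bounded. Since $\mu_V$ is quadratic, $E_{\gamma_\ell}=O(t^{-1-c})$. By (3.2), every solution $g$ of $\cS$ stays at bounded distance from $\gamma_0$, and so
$$
|g(t)v|=O(t^{-1/2}).
\leqno{(3.5)}
$$

Suppose that $\xi(t)\in\fp$ is bounded and that $\int^\infty|\xi\gamma_0v|^2dt<\infty$. As $\int^\infty dt/t$ diverges, there is a sequence $t_n\to\infty$ along which $\xi\ell_0v_1\to0$. Passing to a subsequence, we may assume $\xi\to\xi_\infty$ and $\ell_0v_1\to y$. Then $\xi_\infty y=0$ and $\mu_V(y)=\lambda/2$. Since $\sqrt{-1}\,\xi_\infty$ fixes $y$, equivariance gives $[\xi_\infty,\lambda]=0$, that is, $\xi_\infty\in\fl$.

\medskip\noindent
{\em Step} (S): Let $\fq$ be the orthogonal complement of $\fp\cap\fl$ in $\fp$. Consider the $\fq$-component of $\mu(e^\eta\sigma(w))$ for $(\eta,w)\in\fq\times V$ near the origin. By (1.1), its derivative in $\eta$ at the origin is the positive definite form $2(\eta_M,\eta'_M)(x_0)$. Its derivative in $w$ vanishes there, because $V$ is orthogonal to the orbit. The implicit function theorem gives a smooth map $w\mapsto\eta(w)\in\fq$ with
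$$
\mu(e^{\eta(w)}\sigma(w))\in\fl,\qquad\eta=O(|w|^2),\quad d\eta=O(|w|).
\leqno{(3.6)}
$$
Thus $\eta(w)$ is the critical point of the Kempf-Ness function in the directions complementary to the stabilizer.

For $\xi\in\fp\cap\fl$, the field $\xi_M$ corresponds under $\sigma$ to the linear field $\xi w$. By (1.1), it follows that $\langle\mu(\sigma(w)),\xi\rangle=(\xi w,w)+O(|w|^3)$. Since $\xi_M(x_0)=0$, applying $e^{\eta(w)}$ changes this value by $O(|w|^3)$. Therefore
$$
\mu(e^{\eta(w)}\sigma(w))=\mu_V(w)+O(|w|^3).
\leqno{(3.7)}
$$

Put $s:=t$, $\zeta:=0$ and $a_\ell:=e^{\eta(w)}$, where $w:=\ell(t)v$. By (3.5) for $\cS'$ and $(*)$, we have $|w|=O(t^{-1/2})$; this is trivial if $v=0$. Since $\dot w=O(|w|^3)$, (3.6) gives
$$
\dot\gamma_\ell\gamma_\ell^{-1}=-\mu_V(w)+O(|w|^4).
$$
By (3.7), $E_{\gamma_\ell}=O(t^{-3/2})$.

Finally, $\gamma_0x\to x_0$. Hence if $\xi(t)$ is bounded and $|\xi_M(\gamma_0x)|^2$ is integrable, some limit point of $\xi(t)$ vanishes at $x_0$, and so lies in $\fl$.

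\medskip\noindent
{\em Step} (U): Put $s:=t$, $\zeta:=2t\beta$ and $a_\ell:=1$. Then $\dot\gamma_\ell\gamma_\ell^{-1}=-\mu(\ell x')$, so that
$$
E_{\gamma_\ell}=|\mu(\ell e^{-t\beta}x)-\mu(\ell x')|.
$$
The field $\beta_M$ is linear in suitable holomorphic coordinates at $x'$, because $\sqrt{-1}\beta$ generates a compact torus fixing $x'$. Hence the convergence in (2.1) is exponential. On the compact manifold $M$, the map $\ell$ has Lipschitz constant at most $\exp\{Cd([\ell],[1])\}$, which is $e^{o(t)}$ by (3.3) and $(*)$. Thus $E_{\gamma_\ell}=O(e^{-ct})$ for some $c>0$.

Every limit point $y$ of $\gamma_0x$ satisfies $\mu(y)=\beta$ by (3.3). If $\xi(t)$ is bounded and $|\xi_M(\gamma_0x)|^2$ is integrable, some limit point $\xi_\infty$ vanishes at such a $y$. As before, $\xi_\infty$ then commutes with $\beta$.

\medskip
We collect what has been proved.

\medskip\noindent
{\bf Theorem E:}
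{\em In each of the three steps, the following hold.}

\smallskip\noindent
(a) {\em For every $R$ and all large $t$, uniformly for the solutions $\ell$ satisfying $(*)$, the error $E_{\gamma_\ell}(t)$ is bounded by an integrable function of $t$, and $a_\ell(t)\to1$.}

\smallskip\noindent
(b) {\em The path $\gamma_0(t)x$ stays in a compact subset of $M$. If $\xi(t)\in\fp$ is bounded and $\int^\infty|\xi_M(\gamma_0x)|^2dt<\infty$, then $\xi(t_n)\to\xi_\infty\in\fp\cap\fl$ for some sequence $t_n\to\infty$.}

\section{The limit of the renormalized flow}

This section proves Theorem A. A path $g$ solves (1.2) for $x$ exactly when $gb^{-1}$ solves it for $bx$. We may therefore assume that $x$ is adapted and $b=1$. Let $Z=Z^*$ be the common centralizer of the $\lambda_j$. It suffices to show that, for every solution $g$,
$$
[\,g(t)\,e^{\Lambda(t)/2}\,]\ \text{ converges to }[z]\text{ for some }z\in Z,
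\leqno{(4.1)}
$$
since the limit (1.3) is then $z^*z$.

We use induction on the number of remaining steps. For the final linear system, $v=0$, the solutions are constant, and $\Lambda=0$. So consider a step from $\cS$ to $\cS'$, and assume (4.1) for $\cS'$, with the function $\Lambda'$. By construction,
$$
\Lambda(t)=\zeta(t)+\Lambda'(s(t)).
\leqno{(4.2)}
$$

Write $g=ke^{\xi}\gamma_0$. By (3.2) and Theorem E(a), $\xi(t)$ is bounded. Integrating (3.1), we obtain
$$
\int^\infty\!\!\int_0^1|\xi_M(e^{\tau\xi}\gamma_0x)|^2\,d\tau\,dt<\infty.
$$
The differential of $e^{\tau\xi}$ carries $\xi_M(\gamma_0x)$ to $\xi_M(e^{\tau\xi}\gamma_0x)$. As $\tau\xi$ and $\gamma_0x$ range over compact sets, these two vectors have uniformly comparable lengths. Hence Theorem E(b) yields $t_n\to\infty$ with $\xi(t_n)\to\xi_\infty\in\fp\cap\fl$.

We now restart the approximation at the time $t_n$. Let $\ell_n$ be the solution of $\cS'$ with
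$$
\ell_n(s(t_n))=e^{\xi_\infty}\ell_0(s(t_n)),
$$
and put $\gamma_n:=\gamma_{\ell_n}$. By (3.2) for $\cS'$, condition $(*)$ holds for $\ell_n$ at all $t\geq t_n$, with $R=|\xi_\infty|$ independent of $n$. Since $\zeta$ centralizes $L$, we have at $t=t_n$
$$
d([g],[\gamma_n])=d\bigl([e^{\xi(t_n)}],\,[a_{\ell_n}e^{\xi_\infty}a_{\ell_0}^{-1}]\bigr),
$$
and this tends to $0$ as $n\to\infty$. By (3.2) and Theorem E(a), it follows that
$$
\delta_n:=\sup_{t\geq t_n}d([g(t)],[\gamma_n(t)])\to0.
\leqno{(4.3)}
$$

On the other hand, (4.2) gives
$$
\gamma_n(t)\,e^{\Lambda(t)/2}=a_{\ell_n}(t)\,\ell_n(s(t))\,e^{\Lambda'(s(t))/2}.
$$
For fixed $n$, the inductive hypothesis shows that the class of this element converges to $[z_n]$, where $z_n\in L$ centralizes $\Lambda'$. Hence $z_n\in Z$. By (4.3),
$$
\limsup_{t\to\infty}\;d\bigl([g(t)e^{\Lambda(t)/2}],[z_n]\bigr)\le\delta_n.
$$
Thus $[g(t)e^{\Lambda(t)/2}]$ is Cauchy as $t\to\infty$. The image of $Z$ is closed in the complete space $K\backslash G$, so (4.1) follows.

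\section{Proof of Corollaries B, C and Theorem D}

\noindent
{\em Proof of Corollary B}: Let $P$ be the parabolic subgroup whose Lie algebra is the sum of those joint eigenspaces of $(\operatorname{ad}\lambda_0,\dots,\operatorname{ad}\lambda_r)$ with lexicographically nonnegative eigenvalue. For $p\in P$, the path $e^{-\Lambda/2}pe^{\Lambda/2}$ is bounded. Write $b=pk$ with $p\in P$ and $k\in K$. By Theorem A, $[g(t)]$ is at bounded distance from $[e^{-\Lambda/2}b]$, and hence from
$$
[e^{-\Lambda/2}k]=[\exp(-\Ad(k^{-1})\Lambda/2)].
$$
Now $[g]=[\exp(\frac12\log h)]$, and the exponential map at $[1]$ does not decrease distances. This gives (1.4).

It remains to compare Section 2 with the recursion defining the filtration in \cite{IN}. That recursion works in the fiber of the good moduli space through the given point, and stops if the point is closed. Otherwise, it selects the shortest rational filtration whose order of contact with the closed point is at least $1$. It then blows up the closed point, and continues with the limit of the given point, taken in the center of its instability stratum.

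In the algebraic setting, we may take $\sigma$ in Step (S) from Luna's slice theorem \cite{Lu}. The fiber is then the quotient stack of the null cone of $V$ by $H$, and the order of contact is the least weight occurring in $v$. Hence the selected filtration is the $\lambda$ of Step (N). The next point is $[v_1]$, in the semistable part of $\mathbb P(V_1)$ modulo the centralizer of $\lambda$.

Our recursion uses $v_1\in V_1$ instead, and this makes no difference. Indeed, let $\mu_V(y)=\lambda/2$, and let $\mathfrak h'\subset\fl$ be the stabilizer of $y$. The stabilizer of $[y]$ is the orthogonal sum $\mathfrak h'\oplus\mathbb C\lambda$. A slice at $y$ projects to a slice at $[y]$, on which $\lambda$ acts trivially. So the summand $\mathbb C\lambda$ never contributes to a later shortest filtration, and the two recursions agree. The filtration of $x$ is therefore $(\Ad(b^{-1})\lambda_j)_j$. As $b=pk$ with $p\in P$, it is also represented by $(\nu_j)_j$.

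\medskip\noindent
{\em Proof of Corollary C}: Take $G=\operatorname{GL}(n,\mathbb C)$ with the trace form, and regard the Lie bracket as a real point $c$ of $V=\operatorname{Hom}(\Lambda^2\mathbb C^n,\mathbb C^n)$. Scaling shows that $0\in\overline{Gc}$. For a suitable multiple of the standard norm on $V$, the Ricci endomorphism of a real nilpotent bracket $c$, in the standard metric, is $\mu_V(c)$ (see \cite{La}). Hence the Ricci flow is $h_t=g^*g$ for a real solution $g$ of (1.2).

By Theorem A, $\mathbb C^n=\bigoplus W_\alpha$, with distinct functions $\rho_\alpha$ of the stated form, such that
$$
h_t(w,w')/\sqrt{\rho_\alpha\rho_{\alpha'}},\qquad w\in W_\alpha,\ w'\in W_{\alpha'},
$$
converges to a positive definite form for which the $W_\alpha$ are orthogonal. The exponents are the eigenvalues of the $-\lambda_j$. They are rational and depend only on $c$.

The $\rho_\alpha$ are totally ordered by growth. The resulting flag consists of the subspaces $\{w\,;\,h_t(w,w)=O(\rho_\alpha)\}$, which are defined over $\mathbb R$ because $h_t$ is real. Adding terms of slower growth to $w$ or $w'$ does not change the above limits. We may therefore replace the $W_\alpha$ by a real splitting of the flag. Orthonormal real bases of these spaces give the $e_i$.

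\medskip\noindent
{\em Proof of Theorem D}: We first recall the setting. Let $X$ be the underlying manifold and $J_0$ its complex structure. Let $\mathcal J$ be the space of $\omega$-compatible almost complex structures. For $\xi=\sqrt{-1}\kappa\in\fp$, let $u_\xi$ be the Hamiltonian of $\kappa$ with mean zero. We normalize it so that $\mathcal L_{J\kappa_X}\omega=dd^c_Ju_\xi$ for integrable $J\in\mathcal J$, and we give $\fp$ the $L^2$ inner product of these functions. We use the following known facts.

\smallskip\noindent
(i) Up to a positive constant, $J\mapsto\bar S-S(J)$ is a moment map for the Hamiltonian group acting on $\mathcal J$. Here $S$ is the Hermitian scalar curvature and $\bar S$ its mean (Fujiki, Donaldson; see \cite{Do}).

\smallskip\noindent
(ii) There is a finite-dimensional unitary $K$-module $V\subset T_{J_0}\mathcal J$, orthogonal to the complexified tangent space of the Hamiltonian orbit. On a ball $B\subset V$ about $0$, there is a $K$-equivariant holomorphic Kuranishi map $\Phi:B\to\mathcal J$, with $\Phi(0)=J_0$ and with $d\Phi_0$ the inclusion. The set where $\Phi$ is integrable is analytic (\cite{Sz}, \cite{CS}). For $v$ in this set, $X_v:=(X,\Phi(v))$.

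\smallskip\noindent
(iii) The weak Calabi flow is a semigroup $C_\tau$ which does not increase $d_2$. It agrees with the smooth flow $\dot\varphi=S-\bar S$ as long as the latter exists (\cite{St}, \cite{BDL}).

\smallskip
Put $\Omega:=\{g\in G\,;\,gv\in B\}$. Since $|gv|^2$ is convex on $K\backslash G$, the set $K\backslash\Omega$ is convex. The integrable locus is analytic and $K$-invariant, so it contains $\Omega v$. The $X_{gv}$ thus form a holomorphic family over $\Omega$, on which $K$ acts.

Complexifying the infinitesimal action gives a flat holomorphic connection on this family. Its holonomy is trivial, since $\Omega$ retracts onto $K$. We obtain biholomorphisms $f_g:X_v\to X_{gv}$ with $f_{kg}=kf_g$, and we define $\omega_g:=f_g^*\omega$. Along a path in $\Omega$,
$$
\tfrac d{dt}\,\omega_g=dd^c(f_g^*u_\xi),\qquad\xi=(\dot gg^{-1})_{\fp}.
$$
Hence $[g]\mapsto\omega_g$ preserves the lengths of paths. By convexity,
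$$
d_2(\omega_g,\omega_{g'})\le d([g],[g']),\qquad g,g'\in\Omega.
\leqno{(5.1)}
$$

We next repeat Step (S). Rescale the norm of $V$ to absorb the constant in (i); this does not affect $\Lambda$. The computation preceding (3.7), together with (i) and (ii), gives
$$
\bar S-S(\Phi(w))=u_{\mu_V(w)}+q(w)+O(|w|^3)
$$
in every $C^m$-norm. Here $q$ is a real quadratic map whose values are orthogonal to the constants and to all $u_\xi$.

The linearization of $\bar S-S$ at the cscK metric is a multiple of the Lichnerowicz operator, which is invertible on such functions. Choose a quadratic map $\psi(w)$ whose image under this linearization is $-q(w)$. For small $w$ with $\Phi(w)$ integrable, the K\"ahler metric $\tilde\omega_w:=\omega+dd^c_{\Phi(w)}\psi(w)$ then satisfies
$$
\bar S-S(\tilde\omega_w)=u_{\mu_V(w)}+O(|w|^3).
\leqno{(5.2)}
$$

Let $\ell(t)$ be a solution of $(G,V,\mu_V,v)$ starting at $1$. Put $w:=\ell(t)v$ and, for large $t$, $\theta_t:=f_{\ell(t)}^*\tilde\omega_w$. By (3.5), $|w|=O(t^{-1/2})$. The velocity of $\theta_t$ has the potential
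$$
\dot\varphi=f_\ell^*\{-u_{\mu_V(w)}+O(|w|^4)\}.
$$
Indeed, $\psi=O(|w|^2)$, its variation in $t$ is $O(|w|^4)$, and the vector field generating $f_\ell$ is $O(|w|^2)$. By (5.2),
$$
E(t):=\|\dot\varphi-(S(\theta_t)-\bar S)\|_{L^2(\theta_t)}=O(t^{-3/2}).
$$

The smooth Calabi flow starting at $\theta_t$ exists for a short time. Hence by (iii), $d_2(C_\tau\theta_t,\theta_{t+\tau})\le\tau E(t)+o(\tau)$, and so
$$
d_2(\omega(t+\tau),\theta_{t+\tau})\le d_2(\omega(t),\theta_t)+\tau E(t)+o(\tau).
$$
Since $E$ is integrable, $d_2(\omega(t),\theta_t)$ is bounded. Moreover, $d_2(\theta_t,\omega_{\ell(t)})=O(|w|^2)$.

By Theorem A, $[\ell(t)]$ is at bounded distance from $[e^{-\Lambda(t)/2}b]$. In particular, $e^{-\Lambda(t)/2}b\in\Omega$ for large $t$. Theorem D now follows from (5.1).

\begin{thebibliography}{99}

\bibitem{BDL} R.~Berman, T.~Darvas and C.~H.~Lu, {\it Convexity of the extended K-energy and the large time behavior of the weak Calabi flow}, Geom. Topol. {\bf 21} (2017), 2945--2988.

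\bibitem{CS} X.~X.~Chen and S.~Sun, {\it Calabi flow, geodesic rays, and uniqueness of constant scalar curvature K\"ahler metrics}, Ann. of Math. {\bf 180} (2014), 407--454.

\bibitem{Do} S.~K.~Donaldson, {\it Remarks on gauge theory, complex geometry and $4$-manifold topology}, in: Fields Medallists' Lectures, World Scientific, 1997, 384--403.

\bibitem{GRS} V.~Georgoulas, J.~Robbin and D.~Salamon, {\it The moment-weight inequality and the Hilbert-Mumford criterion}, Lecture Notes in Math. {\bf 2297}, Springer, 2021.

\bibitem{HKKP} F.~Haiden, L.~Katzarkov, M.~Kontsevich and P.~Pandit, {\it Semistability, modular lattices, and iterated logarithms}, J. Differential Geom. {\bf 123} (2023), 21--66.

\bibitem{HKKP2} F.~Haiden, L.~Katzarkov, M.~Kontsevich and P.~Pandit, {\it Iterated logarithms and gradient flows}, arXiv:1802.04123.

\bibitem{IN} A.~Ib\'a\~nez N\'u\~nez, {\it Refined Harder-Narasimhan filtrations in moduli theory}, arXiv:2311.18050.

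\bibitem{Ke} G.~Kempf, {\it Instability in invariant theory}, Ann. of Math. {\bf 108} (1978), 299--316.

\bibitem{Ki} F.~Kirwan, {\it Cohomology of quotients in symplectic and algebraic geometry}, Math. Notes {\bf 31}, Princeton Univ. Press, 1984.

\bibitem{La} J.~Lauret, {\it The Ricci flow for simply connected nilmanifolds}, Comm. Anal. Geom. {\bf 19} (2011), 831--854.

\bibitem{Lu} D.~Luna, {\it Slices \'etales}, M\'em. Soc. Math. France {\bf 33} (1973), 81--105.

\bibitem{M} T.~Mabuchi, {\it Asymptotics of polybalanced metrics under relative stability constraints}, Osaka J. Math. {\bf 48} (2011), 845--856.

\bibitem{Ne} L.~Ness, {\it A stratification of the null cone via the moment map}, Amer. J. Math. {\bf 106} (1984), 1281--1329.

\bibitem{Sj} R.~Sjamaar, {\it Holomorphic slices, symplectic reduction and multiplicities of representations}, Ann. of Math. {\bf 141} (1995), 87--129.

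\bibitem{St} J.~Streets, {\it The consistency and convergence of K-energy minimizing movements}, Trans. Amer. Math. Soc. {\bf 368} (2016), 5075--5091.

\bibitem{Sz} G.~Sz\'ekelyhidi, {\it The K\"ahler-Ricci flow and K-polystability}, Amer. J. Math. {\bf 132} (2010), 1077--1090.

\end{thebibliography}
\end{document}
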